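\documentclass[10pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\CC}{{\mathcal C}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\keywords{nonlocal operators, fractional mean curvature flow, viscosity solutions, infimal convolution, partial regularity.}

\title[Partial regularity for the fractional mean curvature flow]{Partial regularity of viscosity solutions to the fractional mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a non-fattening viscosity solution of the fractional mean curvature flow which is flat at one scale is a smooth graph, with no assumption on its perimeter or on its number of sheets. As a consequence, almost every level set of the level set flow, and every flow issuing from a smooth bounded set of positive fractional curvature, is a classical solution outside a closed set of measure zero.
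\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the regularity of viscosity solutions to the geometric evolution
\begin{equation}\label{flow}
V=-H_{E(t)}\quad\mbox{ on }\partial E(t),
\end{equation}
where $E(t)\subset\R^n$, $n\geq2$, and $V$ is the outer normal velocity. For $s\in(0,1)$,
$$H_E(x):=\mbox{p.v.}\int_{\R^n}\frac{1-2\chi_E(y)}{|x-y|^{n+s}}\,dy$$
is the fractional mean curvature, that is, the first variation of the fractional perimeter of \cite{CRS}. The flow \eqref{flow} appears as a limit of nonlocal threshold dynamics \cite{CS} and in models of dislocations \cite{I}. Smooth solutions exist for a short time \cite{JL}, but they may develop neckpinches \cite{CSV}. They are continued past the singularities as level sets of the viscosity solution of
\begin{equation}\label{level}
\partial_tu+|\nabla u|\,H_{\{u(\cdot,t)\geq u(x,t)\}}(x)=0\ \mbox{ in }\R^n\times(0,\infty),\qquad u(\cdot,0)=g,
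\end{equation}
see \cite{I,CMP}. This gives a solution for all times, but does not say whether it is still a surface.

\medskip

The local counterpart of \eqref{flow} is the mean curvature flow, and there the question has a classical answer. By Brakke's theorem \cite{B} (see also \cite{KT}), a weak flow which is close to a plane \emph{of multiplicity one} is smooth. Evans and Spruck \cite{ES} proved that almost every level set of the viscosity solution is a Brakke flow of unit density, and hence is smooth almost everywhere. Much finer results hold for mean convex sets \cite{W}. A viscosity approach to the regularity of flat solutions was developed in \cite{S,Wa}.

\medskip

For the fractional curvature, the stationary theory starts from the improvement of flatness theorem of Caffarelli, Roquejoffre and Savin \cite{CRS}. It has been extended to surfaces of bounded curvature in the viscosity sense \cite{M}, to almost minimizers \cite{DSVV} and, very recently, to stationary sets \cite{Stat}. The regularity results that we know for the evolution are of a global nature. Entire Lipschitz graphs are treated in \cite{SV,CN}. The closest work to ours is that of Cameron \cite{C}, who shows that a set lying at finite distance from an entire Lipschitz subgraph becomes a Lipschitz subgraph after a finite time. As far as we know, no local regularity theorem was available, and it was open whether the viscosity solution issuing from a general bounded set has regular points after its first singular time.

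Our purpose is to prove the fractional versions of the local regularity theorem of Brakke and of the almost everywhere regularity theorem of Evans and Spruck. A viscosity solution of \eqref{flow} will be a pair $(F^+,F^-)$ of closed sets in space-time, which play the roles of $E$ and of its complement. It is non-fattening when $F^+\cap F^-$ has Lebesgue measure zero (see Definition \ref{defVisc}). We write $x=(x',x_n)$, and $B'_r$ for balls of $\R^{n-1}$.

\begin{theorem}\label{Flat}
Let $n\geq2$ and $s\in(0,1)$. There exists $\delta_0=\delta_0(n,s)>0$ with the following property. Let $(F^+,F^-)$ be a non-fattening viscosity solution of \eqref{flow} in $B_1\times(-1,0)$ such that
$$F^+(t)\cap B_1\subset\{x_n\leq\delta_0\},\qquad F^-(t)\cap B_1\subset\{x_n\geq-\delta_0\},\qquad -1<t<0.$$
Then, for $-\frac14<t<0$ and inside the cylinder $B'_{1/4}\times(-\frac12,\frac12)$,
$$F^+(t)=\{x_n\leq w(x',t)\},\qquad F^-(t)=\{x_n\geq w(x',t)\}.$$
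The function $w$ is $C^\infty$ in $x'$ and Lipschitz in $t$, with $|\partial_tw|+|D^j_{x'}w|\leq C(n,s,j)$ for every $j$, and
$$\partial_tw=-\sqrt{1+|\nabla w|^2}\;H_{F^+(t)}(x',w(x',t))\quad\mbox{ a.e. in }B'_{1/4}\times(-\tfrac14,0).$$
\end{theorem}

There is no hypothesis on the perimeter, and the solution may a priori have any number of sheets in the slab. For the classical flow this statement is false, as three parallel planes show. The non-fattening assumption cannot be dropped, because of the static solution $F^+=\{x_n\leq\delta_0\}$, $F^-=\{x_n\geq-\delta_0\}$.

The central step of the proof uses the method by which Barrios and Medina \cite{BM}, extending \cite{JJ}, showed that viscosity solutions of fractional $p$-Laplace equations are weak solutions (see \cite{CL} for a related argument on nonlocal minimal graphs). One replaces the solution by its infimal convolution. This is still a supersolution, and its semiconcavity bounds the nonlinear singular integrand \emph{from one side}, which is enough to integrate the pointwise inequality. In our equation the curvature is multiplied by $\sqrt{1+|\nabla w|^2}$ and is not known to be a function, so we do not let the convolution parameter tend to zero. We tie it instead to the flatness $\eps$. The equation is linear up to a relative error $\eps^2$, and we choose the semiconcavity constant to be $\eps^{-2}$. The one-sided bound then absorbs the whole nonlinearity, and what remains is a weak form of the fractional heat equation with bounded right hand side (Lemma \ref{lemInf}). From there we iterate as in \cite{CRS}.

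Before this, the solution has to be shown to be a graph with slope of order $\eps$. We do it by doubling the variables in the manner of Ishii and Lions \cite{IL}. The two-point argument is related to the propagation of moduli of continuity in \cite{C}, but it is local and its constants are linear in $\eps$ (Proposition \ref{propLip}).

\medskip

We call a point of $F^+\cap F^-$ \emph{regular} if near it, after a rotation, the solution is described by a function $w$ as in Theorem \ref{Flat}. The remaining points of $F^+\cap F^-$ form the \emph{singular set}, which is relatively closed.

\begin{theorem}\label{Generic}
Let $g\in C^2_c(\R^n)$ and let $u$ be the viscosity solution of \eqref{level}. For almost every $\lambda\in\R$, the singular set $\Sigma_\lambda$ of $(\{u\geq\lambda\},\{u\leq\lambda\})$ satisfies
$$\HH^{n-1}(\Sigma_\lambda(t))=0\quad\mbox{ for a.e. }t>0.$$
\end{theorem}

When the initial set has positive curvature, no level has to be discarded.

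\begin{theorem}\label{MeanConvex}
Let $E_0$ be a smooth bounded open set with $H_{E_0}>0$ on $\partial E_0$. Let $u$ solve \eqref{level}, where $0\leq g\in C_c(\R^n)$, $\{g>1\}=E_0$ and $\{g\geq1\}=\overline{E_0}$. Then $(\{u\geq1\},\{u\leq1\})$ is non-fattening, and its singular set satisfies $\HH^{n-1}(\Sigma(t))=0$ for a.e. $t>0$.
\end{theorem}

Both results follow by applying Theorem \ref{Flat} at the points of differentiability of a Lipschitz function, much as a flatness theorem is used for partial regularity in \cite{ASS}. We do not obtain a bound on the dimension of the singular set, and we make no claim on the exceptional levels in Theorem \ref{Generic}, where fattening may occur \cite{CDNV}.

\medskip

Section 2 contains the definitions, the equation for graphs and the linear estimates that we need. Theorem \ref{Flat} is proved in Section 3, and Theorems \ref{Generic} and \ref{MeanConvex} in Section 4.

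\medskip

Unless we indicate otherwise, $C$ and $c$ are positive constants depending only on $n$ and $s$.

\section{Preliminaries}
\subsection{Notions of solutions}
We set
$$\sigma:=1+s,\qquad K(Z):=|Z|^{-n-s},\qquad a(p):=\sqrt{1+|p|^2}.$$
Suppose that a closed set $F\subset\R^n$ has an exterior tangent ball at $x\in F$, and let $T$ be the tangent half-space that does not contain the ball. Then
$$H_F(x)=2\int_{\R^n}(\chi_T-\chi_F)(y)K(x-y)\,dy$$
is well defined in $(-\infty,+\infty]$. If $F\cap B_\rho(x)$ lies on one side of a graph over $B'_\rho(x')$ which passes through $x$ and has Hessian bounded by $M$, then
\begin{equation}\label{split}
H_F(x)\geq\int_{|Z|>\rho}\big(1-2\chi_F(x+Z)\big)K(Z)\,dZ-CM\rho^{1-s}.
\end{equation}

\begin{definition}\label{defVisc}
Let $I$ be an open interval and $\Omega\subset\R^n$ an open set. A relatively closed set $F\subset\R^n\times I$, with time slices $F(t)$, is a \emph{subsolution} of \eqref{flow} in $\Omega\times I$ if the following holds. Whenever $(x_0,t_0)\in F\cap(\Omega\times I)$ and $\varphi$ is a smooth function with $\varphi(x_0,t_0)=0$, $\nabla\varphi(x_0,t_0)\neq0$ and $\varphi\geq0$ on $F$ near $(x_0,t_0)$, we have
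$$\partial_t\varphi(x_0,t_0)+|\nabla\varphi(x_0,t_0)|\,H_{F(t_0)}(x_0)\leq0.$$
A \emph{viscosity solution} is a pair $(F^+,F^-)$ of subsolutions with $F^+\cup F^-=\R^n\times I$. It is \emph{non-fattening} if $\Gamma:=F^+\cap F^-$ has Lebesgue measure zero in $\R^{n+1}$.
\end{definition}

This notion is invariant under rigid motions, under the exchange of $F^+$ and $F^-$, and under the scaling $(x,t)\mapsto(rx,r^\sigma t)$.

We will use the following facts from \cite{I,CMP}. For $g\in C_c(\R^n)$, problem \eqref{level} has a unique bounded continuous viscosity solution $u$, which has compact support on bounded time intervals. Sub- and supersolutions satisfy the comparison principle. Translates and monotone continuous functions of a solution are solutions, and $\chi_{\{u\geq\lambda\}}$ and $\chi_{\{u\leq\lambda\}}$ are subsolutions. Testing the latter with $1+\varphi$ shows that $(\{u\geq\lambda\},\{u\leq\lambda\})$ is a solution in the sense of Definition \ref{defVisc}. Since the level sets are disjoint, it is non-fattening for all but countably many $\lambda$.

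In the iteration, flatness has to include the tail of the solution.

\begin{definition}\label{defFlat}
Given $x_0\in\R^n$ and a unit vector $\nu$, let
$$\Pi:=\{(y-x_0)\cdot\nu\leq0\},\qquad D(t):=(F^+(t)\setminus\Pi)\cup(F^-(t)\cap\Pi).$$
The solution is \emph{$\eps$-flat} in $Q_r(x_0,t_0):=B_r(x_0)\times(t_0-r^\sigma,t_0)$ in the direction $\nu$ if, for every $t\in(t_0-r^\sigma,t_0)$,
$$D(t)\cap B_r(x_0)\subset\{|(y-x_0)\cdot\nu|\leq\eps r\},\qquad r^s\int_{D(t)\setminus B_r(x_0)}K(y-x_0)\,dy\leq\eps.$$
\end{definition}

We write $Q_r:=Q_r(0,0)$. Both $\chi_{F^+(t)}$ and $1-\chi_{F^-(t)}$ agree with $\chi_\Pi$ outside $D(t)$, and $\eps$-flatness in $Q_1$ implies
\begin{equation}\label{tail}
\int_{D(t)}(1+|y|)^{-n-s}\,dy\leq C\eps.
\end{equation}

\subsection{Auxiliary results}
We first write the equation for graphs. Fix $\varrho>0$ and an even function $\vartheta\in C_c^\infty(B'_\varrho)$ with $0\leq\vartheta\leq1$ and $\vartheta=1$ in $B'_{\varrho/2}$. For a function $w$ on $\R^{n-1}$ put
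$$p_\pm:=\frac{w(x')-w(x'\pm z)}{|z|},\qquad \delta^2w(x',z):=2w(x')-w(x'+z)-w(x'-z).$$
With $\G(p):=\int_0^p(1+\tau^2)^{-\frac{n+s}2}d\tau$, we define
$$N[w](x'):=\int_{\R^{n-1}}\big(\G(p_+)+\G(p_-)\big)\frac{\vartheta(z)\,dz}{|z|^{n-1+s}},\qquad \Lambda w(x'):=\int_{\R^{n-1}}\delta^2w(x',z)\frac{\vartheta(z)\,dz}{|z|^{n+s}}.$$
Since $\G$ is odd,
\begin{equation}\label{mu}
N[w](x')=\int_{\R^{n-1}}\mu_w\,\delta^2w\,\frac{\vartheta(z)\,dz}{|z|^{n+s}},\qquad \mu_w(x',z):=\int_0^1\G'\big(\tau p_+-(1-\tau)p_-\big)d\tau.
\end{equation}
The factor $\mu_w$ is even in $z$, and $1-CL^2\leq\mu_w\leq1$ if $w$ is $L$-Lipschitz. Since $\G$ is increasing, $N[w](x')\geq N[\psi](x')$ whenever $w-\psi$ has a global maximum at $x'$.

\begin{lemma}\label{lemGraph}
Let $(F^+,F^-)$ be a non-fattening solution in $B_1\times I$ and let $\varrho<b\leq\frac12$. Assume that $F^+(t)=\{x_n\leq w\}$ and $F^-(t)=\{x_n\geq w\}$ in $B'_b\times(-\frac12,\frac12)$, where $w$ is continuous and $|w|\leq\frac14$. Then there are functions $\Phi^\pm(x,t)$, defined for $|x'|<b-\varrho$, $|x_n|\leq\frac14$, $t\in I$, with these properties.
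\begin{itemize}
\item[(i)] If a smooth function $\psi$ touches $w$ from above at $(x',t)$, with $|x'|<b-\varrho$, then at that point
$$\partial_t\psi+a(\nabla\psi)\big(N[w]+\Phi^+(x',w,t)\big)\leq0.$$
If it touches from below, the opposite inequality holds with $\Phi^-$ in place of $\Phi^+$.
\item[(ii)] $\Phi^\pm$ are smooth in $x$, with bounds depending only on $n$, $s$, $\vartheta$ and the order of the derivative. Moreover $\Phi^+$ is lower semicontinuous, $\Phi^-$ is upper semicontinuous, and $\Phi^+(\cdot,t)=\Phi^-(\cdot,t)$ for a.e. $t$.
\item[(iii)] If the solution is $\eps$-flat in $Q_1$ in the direction $e_n$, then $|\Phi^\pm|\leq C(\vartheta)\eps$ for $|x_n|\leq\eps$.
\end{itemize}
\end{lemma}

\begin{proof}
Define
\begin{align*}
\Phi^+(x,t):={}&\int_{\R^n}(1-2\chi_{F^+(t)}(y))\,(1-\vartheta(x'-y'))K(x-y)\,dy\\
&+2\int_{|y_n|\geq1/2}(\chi_{\{y_n\leq0\}}-\chi_{F^+(t)})(y)\,\vartheta(x'-y')K(x-y)\,dy,
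\end{align*}
and let $\Phi^-$ be the same expression with $1-\chi_{F^-(t)}$ in place of $\chi_{F^+(t)}$. Integrating along vertical lines we find $H_{F^+(t)}=N[w]+\Phi^+$ at the points where the graph is touched from above, and $-H_{F^-(t)}=N[w]+\Phi^-$ where it is touched from below. Thus (i) is Definition \ref{defVisc} with $\varphi=\pm(\psi-x_n)$.

The kernels in $\Phi^\pm$ are non-negative, smooth in $x$ and bounded by $C(1+|y|)^{-n-s}$, together with their derivatives. Hence (ii) follows from Fatou's lemma, because $F^\pm$ are closed and $|\Gamma(t)|=0$ for a.e. $t$. Finally, both integrals vanish if $F^+(t)$ is replaced by $\{y_n\leq x_n\}$. This set differs from $F^+(t)$ only in $D(t)\cup\{|y_n|\leq\eps\}$, so \eqref{tail} gives (iii) for $\Phi^+$. The case of $\Phi^-$ is the same.
\end{proof}

The slices $\Gamma(t)$ may have positive measure at exceptional times. We will deal with them by the following remark: if $m\geq0$ is bounded and upper semicontinuous on a compact interval $[t_1,t_2]$ and $\kappa>0$, there is a smooth function $B$ such that
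\begin{equation}\label{major}
B'\geq m,\qquad B(t_1)=0,\qquad B(t_2)\leq\kappa+\int_{t_1}^{t_2}m\,dt.
\end{equation}
Indeed, $m$ is a decreasing limit of continuous functions.

We close the section with two linear estimates.

\begin{lemma}\label{lemHeat}
Let $\varrho=\frac1{64}$, $\beta\in(0,s)$ and $T\in(-\frac18,0)$. Let $v$ be smooth in $B'_{3/32}\times(-\frac38,T]$, with $|v|+|\nabla v|\leq M$ there and $|\partial_tv+\Lambda v|\leq M$ for $|x'|<\frac1{16}$. Then there is $p\in\R^{n-1}$, with $|p|\leq C(\beta)M$, such that
$$|v(x',t)-v(0,T)-p\cdot x'|\leq C(\beta)M\big(|x'|+|t-T|^{1/\sigma}\big)^{1+\beta}\quad\mbox{ in }B'_{1/32}\times(-\tfrac14,T].$$
\end{lemma}

\begin{proof}
Let $\zeta$ be a smooth cut-off which equals $1$ on $B'_{1/32}\times(-\frac14,0)$ and vanishes for $|x'|\geq\frac1{16}$ and for $t\leq-\frac5{16}$. We have
\begin{equation}\label{comm}
\delta^2(\zeta v)-\zeta\,\delta^2v=v\,\delta^2\zeta+\sum_\pm\big(v(x'\pm z)-v(x')\big)\big(\zeta(x')-\zeta(x'\pm z)\big),
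\end{equation}
and the right hand side is bounded by $CM|z|^2$. Moreover, $\Lambda$ differs from a positive multiple $c_0(-\Delta)^{\sigma/2}$ of the fractional Laplacian of $\R^{n-1}$ by an operator which is bounded on $L^\infty$. So $U:=\zeta v$ solves $\partial_tU+c_0(-\Delta)^{\sigma/2}U=f$ with $|f|\leq CM$.

The heat kernel $P_t$ of this equation satisfies $\|D^jP_t\|_{L^1}\leq C_jt^{-j/\sigma}$ and $\|\partial_tP_t\|_{L^1}\leq C/t$. Therefore
$$\|\nabla P_t(\cdot+h)-\nabla P_t\|_{L^1}\leq C|h|^\beta t^{-\frac{1+\beta}\sigma},\qquad\|P_{t+\tau}-P_t\|_{L^1}\leq C(\tau/t)^{\frac{1+\beta}\sigma}.$$
Since $1+\beta<\sigma$, Duhamel's formula bounds $U$ by $C(\beta)M$ in $C^{1,\beta}$ with respect to $x'$ and in $C^{(1+\beta)/\sigma}$ with respect to $t$. Take $p:=\nabla U(0,T)$.
\end{proof}

For a bounded Borel function $k(x',t,z)$, even in $z$, we write
$$L_kU:=\int_{\R^{n-1}}\delta^2U(x',z)\,k(x',t,z)\,\frac{dz}{|z|^{n+s}}.$$

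\begin{lemma}\label{lemSchauder}
Let $\gamma>0$ with $\gamma,\sigma+\gamma\notin\mathbb N$, and let $t_*\in[-1,0)$. Assume that $\frac12\leq k\leq2$ and $\sup_{t,z}\|k(\cdot,t,z)\|_{C^\gamma(\R^{n-1})}\leq M$, and let $f$ be a Borel function with $\sup_t\|f(\cdot,t)\|_{C^\gamma}<\infty$. Then there is a unique $U$ with $\sup_t\|U(\cdot,t)\|_{C^{\sigma+\gamma}}<\infty$ such that
$$U(\cdot,t)=\int_{t_*}^t(f-L_kU)\,d\tau,\qquad t_*\leq t<0.$$
It satisfies $\sup_t\|U\|_{C^{\sigma+\gamma}}\leq C(\gamma,M)\sup_t\|f\|_{C^\gamma}$.
\end{lemma}

\begin{proof}
For $\gamma<1$ this is a particular case of the Schauder theorem of Mikulevi\v cius and Pragarauskas \cite{MP}. For the general case we use that, with no sign condition on $k$,
\begin{equation}\label{mapping}
\|L_kU\|_{C^\gamma}\leq C\sup_z\|k(\cdot,t,z)\|_{C^\gamma}\|U\|_{C^{\sigma+\gamma}}.
\end{equation}
By the Leibniz rule it is enough to check \eqref{mapping} for $\gamma<1$. Put $\ell:=\min\{2,\sigma+\gamma\}$. If $\|U\|_{C^{\sigma+\gamma}}\leq1$, then $|\delta^2U|\leq C\min\{1,|z|^\ell\}$, and the increment of $\delta^2U(\cdot,z)$ over a distance $h$ is at most
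$$C\min\{|z|^\ell h^{\sigma+\gamma-\ell},\ |z|^{\ell-1}h^{\sigma+\gamma+1-\ell}\}.$$
Splitting the integral at $|z|=h$ gives \eqref{mapping}.

Now let $\gamma>1$ and assume the lemma for $\gamma-1$. A difference quotient $U^h$ of $U$ in $x'$ solves the equation with right hand side $f^h-L_{k^h}U(\cdot+h)$, which is bounded in $C^{\gamma-1}$ by \eqref{mapping}. Hence $U^h$ is bounded in $C^{\sigma+\gamma-1}$ uniformly in $h$, and the lemma follows by induction.
\end{proof}

\section{Flat viscosity solutions are smooth}
In Subsections \ref{subLip} and \ref{subInf}, $(F^+,F^-)$ is a non-fattening solution in $Q_1$ which is $\eps$-flat in $Q_1$ in the direction $e_n$. The number $\eps>0$ is smaller than a constant depending only on $n$ and $s$, and $\vartheta$ is fixed with $\varrho=\frac1{64}$.

\subsection{Lipschitz estimate}\label{subLip}

\begin{prop}\label{propLip}
There is a continuous function $w$ on $B'_{1/4}\times(-\frac12,0)$ such that $F^+(t)=\{x_n\leq w\}$ and $F^-(t)=\{x_n\geq w\}$ in $B'_{1/4}\times(-\frac12,\frac12)$. It satisfies
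$$|w|\leq\eps,\qquad|w(x',t)-w(y',t)|\leq C\eps|x'-y'|.$$
\end{prop}

\begin{proof}
Let $\theta:=A\eps$, where $A=A(n,s)$ is large and $\eps\leq1/A$. Put
$$\gamma:=\frac{s(1-s)}{8n},\qquad\omega(r):=r-\tfrac14r^{1+\gamma},\qquad\CC:=\overline{B'_{1/2}}\times[-\tfrac12,\tfrac12].$$
Then $\frac12\leq\omega'\leq1$ on $[0,4]$. Fix $x_0'\in B'_{1/4}$, $t_0\in(-\frac12,0)$ and $\kappa_0\in(0,\frac12)$, and let $t_1:=t_0/2$. The function $m(t):=|\Gamma(t)\cap\CC|$ is upper semicontinuous and vanishes a.e. By \eqref{major} there is a smooth function $B\geq0$ on $[-\frac34,t_1]$ with
\begin{equation}\label{choiceB}
B'\geq6\,\theta^{-1}\kappa_0^{-n-s-1}m,\qquad B(t_0)\leq\kappa_0,\qquad B(t_1)=1.
\end{equation}
For $\kappa\in[\kappa_0,1]$ we define $q(t):=\kappa+(t-t_0)^2+B(t)$ and
$$\tau(x',y',t):=\big(|x'-y'|^2+|x'-x_0'|^4+q(t)^2\big)^{1/2},\qquad\Psi(x,y,t):=x_n-y_n-\theta\omega(\tau).$$
We consider $\Psi$ on the compact set where $x\in F^+(t)\cap\CC$, $y\in F^-(t)\cap\CC$ and $t\in[-\frac34,t_1]$, and we claim that $\Psi\leq0$ when $\kappa=\kappa_0$.

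The claim implies the proposition. Indeed, taking $x'=x_0'$, $t=t_0$ and $\kappa_0\to0$ we get $x_n-y_n\leq\theta|x'-y'|$ for all $x\in F^+(t_0)\cap\CC$ with $|x'|<\frac14$ and all $y\in F^-(t_0)\cap\CC$. The two sets are closed and cover $\CC$, so they are the subgraph and the supergraph of a $\theta$-Lipschitz function. This function is continuous in $(x',t)$ because $F^+$ and $F^-$ are closed.

Suppose that the claim is false. Since $x_n-y_n\leq2\eps$, we have $\Psi<0$ when $\kappa=1$. We can therefore fix $\kappa\in(\kappa_0,1)$ for which $\max\Psi=0$. At any maximum point $(\bar x,\bar y,\bar t)$, with $R:=\tau(\bar x',\bar y',\bar t)$, we have
\begin{equation}\label{atmax}
\bar x_n-\bar y_n=\theta\omega(R),\qquad\kappa_0\leq R\leq4/A.
\end{equation}
Thus $R$ is as small as we wish, and
$$|\bar x'-\bar y'|\leq R,\qquad|\bar x'-x_0'|\leq R^{1/2},\qquad|\bar x_n|,|\bar y_n|\leq\eps,\qquad-\tfrac34<\bar t<t_1.$$
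In particular, $B_{1/8}(\bar x)$ and $B_{1/8}(\bar y)$ are contained in $\CC$.

\vspace{4pt}
\noindent STEP 1: \emph{The viscosity inequalities.} For $j\in\mathbb N$, let $(x_j,t_j,y_j,t_j')$ maximize
$$x_n-y_n-\theta\omega(\tau(x',y',t))-\tfrac j2(t-t')^2,\qquad x\in F^+(t)\cap\CC,\quad y\in F^-(t')\cap\CC,$$
with $t,t'\in[-\frac34,t_1]$. A subsequence converges to a maximum point $(\bar x,\bar y,\bar t)$ of $\Psi$, which we fix from now on. Freezing $(y,t')$ gives a smooth test function for $F^+$ at $(x_j,t_j)$, and freezing $(x,t)$ gives one for $F^-$ at $(y_j,t_j')$. When the two inequalities are added, the terms $j(t_j-t_j')$ cancel:
$$a_j^+H_{F^+(t_j)}(x_j)+a_j^-H_{F^-(t_j')}(y_j)\leq-\theta\omega'(\tau)\,\partial_t\tau.$$
Here $a_j^+:=a(\theta\omega'(\tau)\nabla_{x'}\tau)$ and $a_j^-:=a(\theta\omega'(\tau)\nabla_{y'}\tau)$, and $\tau$ is evaluated at $(x_j',y_j',t_j)$. The limits $a^\pm$ of these factors lie in $[1,3]$. Since $|\nabla_{x'}\tau+\nabla_{y'}\tau|\leq2R^{1/2}$ at the limit point, they satisfy $|a^+-a^-|\leq2\theta R^{1/2}$.

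Let $\rho:=R^{5/4}$. Within distance $R/4$ of the contact points, the two test graphs have spatial Hessians bounded by $C\theta/R$. We apply \eqref{split} and let $j\to\infty$, using that $\chi_{F^\pm}$ are upper semicontinuous. We also use that $\kappa_0\leq q/\tau\leq1$ and $q'\geq-2+B'$ at the limit point. The result is
$$a^+A^++a^-A^-\leq2\theta-\tfrac12\theta\kappa_0B'(\bar t),$$
where
$$A^+:=\int_{|Z|>\rho}\big(1-2\chi_{F^+(\bar t)}(\bar x+Z)\big)K(Z)\,dZ-C\theta\rho^{1-s}R^{-1}$$
and $A^-$ is defined in the same way from $F^-(\bar t)$ and $\bar y$. Now $|A^+|\leq C\rho^{-s}$, so we may replace $a^+$ by $a^-$ at the cost of $C\theta R^{1/2}\rho^{-s}$. Let us introduce the sets
\begin{align*}
G&:=\{Z:\ \bar x+Z\notin F^+(\bar t),\ \bar y+Z\notin F^-(\bar t)\},\\
L&:=\{Z:\ \bar x+Z\in F^+(\bar t),\ \bar y+Z\in F^-(\bar t)\}.
\end{align*}
Dividing by $a^-$ and using \eqref{choiceB}, we arrive at
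\begin{equation}\label{master}
2\int_{G\setminus B_\rho}K\leq2\int_{L\setminus B_\rho}K+C\theta\big(\rho^{1-s}R^{-1}+R^{1/2}\rho^{-s}+1\big)-\kappa_0^{-n-s}m(\bar t).
\end{equation}

\vspace{4pt}
\noindent STEP 2: \emph{The set $L$ is thin.} Let $(z,b_1)$ and $(z,b_2)$ belong to $L\cap B_{1/8}$. Then
$$\Psi\big(\bar x+(z,b_1),\bar y+(z,b_2),\bar t\big)\leq0.$$
Translating both $\bar x'$ and $\bar y'$ by $z$ changes $\tau$ by at most $2R^{1/2}|z|+|z|^2$. Hence \eqref{atmax} gives $b_1-b_2\leq\theta(2R^{1/2}|z|+|z|^2)$. This bounds the length of each vertical section of $L\cap B_{1/8}$, and therefore
$$\int_{L\cap B_{1/8}\setminus B_\rho}K\leq C\theta\big(R^{1/2}\rho^{-s}+1\big).$$
Next, since $\bar x_n>\bar y_n$, for each $Z\in L$ one of the points $\bar x+Z$, $\bar y+Z$ lies in $D(\bar t)$. By \eqref{tail}, $\int_{L\setminus B_{1/8}}K\leq C\eps\leq C\theta$.

\vspace{4pt}
\noindent STEP 3: \emph{The set $G$ is large.} Define $c_1>0$ by $\frac32\omega(R)-\omega(\frac32R)=4c_1R^{1+\gamma}$; it depends only on $\gamma$. Put $e:=\bar x-\bar y$ and consider the box
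$$S:=\big\{\bar y+\tfrac12e+\xi:\ |\xi'|\leq c_1R^{1+\gamma},\ |\xi_n|\leq c_1\theta R^{1+\gamma}\big\},\qquad|S|=c\,\theta R^{(1+\gamma)n}.$$
Let $P\in S$. The point $x:=P+e=\bar y+\frac32e+\xi$ satisfies $|x'-\bar x'|\leq R$, so that
$$\tau(x',\bar y',\bar t)\leq\tfrac32R+|\xi'|+3R^{3/2}.$$
Together with \eqref{atmax} this gives
$$x_n-\bar y_n-\theta\omega(\tau(x',\bar y',\bar t))\geq\theta\big(2c_1R^{1+\gamma}-3R^{3/2}\big)>0$$
if $A$ is large. Since $\Psi\leq0$, we conclude that $P+e\notin F^+(\bar t)$. The same computation for the pair $(\bar x,P-e)$ shows that $P-e\notin F^-(\bar t)$. Consequently
$$P\notin F^-(\bar t)\ \Longrightarrow\ P-\bar y\in G,\qquad P\notin F^+(\bar t)\ \Longrightarrow\ P-\bar x\in G.$$
One of these two alternatives holds on a subset of $S$ of measure at least $\frac12(|S|-m(\bar t))$. The translates $S-\bar x$ and $S-\bar y$ are contained in $B_{2R}$. Since $\rho\ll R^{1+\gamma}$, each of them meets $B_\rho$ in measure at most $\frac14|S|$. Recalling that $R\geq\kappa_0$, we obtain
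$$2\int_{G\setminus B_\rho}K\geq c\,\theta R^{\gamma n-s}-\kappa_0^{-n-s}m(\bar t).$$

We insert STEPS 2 and 3 in \eqref{master}. The terms with $m(\bar t)$ cancel, and after dividing by $\theta R^{-s}$ we are left with
$$c\,R^{\gamma n}\leq C\big(R^{\frac{1-s}4}+R^{\frac14}+R^s\big).$$
Since $\gamma n<\min\{\frac{1-s}4,s\}$ and $R\leq4/A$, this is impossible for $A$ large. The claim is proved.
\end{proof}

\begin{lemma}\label{lemTime}
For $|x'|\leq\frac18$ and $t,t'\in(-\frac12,0)$ we have $|w(x',t)-w(x',t')|\leq C\eps|t-t'|^{1/\sigma}$.
\end{lemma}

\begin{proof}
Fix $|x_0'|\leq\frac18$, $-\frac12<t_0<t_1<0$, $r\in(0,1]$ and $\kappa>0$, and let
$$\psi:=w(x_0',t_0)+C_1\eps\sqrt{r^2+|x'-x_0'|^2}+C_2\eps r^{-s}(t-t_0)+\frac\kappa{t_1-t}.$$
If $C_1$ is large, Proposition \ref{propLip} gives $w<\psi$ at $t=t_0$ and wherever $|x'-x_0'|\geq\frac1{16}$. Suppose that $w-\psi$ has a non-negative maximum in $B'_{1/4}\times[t_0,t_1)$. It is then attained at an interior point with $|x'|<\frac3{16}$. Since $|\delta^2\psi|\leq C\eps\min\{|z|^2/r,|z|\}$, at that point $N[w]\geq N[\psi]\geq-C\eps r^{-s}$. Lemma \ref{lemGraph} gives $C_2\eps r^{-s}\leq C\eps r^{-s}$, which is false for $C_2$ large. Hence $w\leq\psi$. Letting $\kappa\to0$ and choosing $r=(t-t_0)^{1/\sigma}$ bounds $w(x_0',t)-w(x_0',t_0)$ from above. The lower bound is symmetric.
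\end{proof}

\subsection{Infimal convolution}\label{subInf}
By the last two results, $v:=w/\eps$ extends continuously to $\overline{B'_{1/8}}\times[-\frac12,0]$, and there
\begin{equation}\label{modv}
|v|\leq1,\qquad|v(x',t)-v(y',t')|\leq C\big(|x'-y'|+|t-t'|^{1/2}\big).
\end{equation}
We now pass from the nonlinear viscosity inequalities to a linear inequality in integral form.

\begin{lemma}\label{lemInf}
For every non-negative $\varphi\in C_c^\infty\big(B'_{5/64}\times(-\frac7{16},-2\eps)\big)$,
$$\Big|\iint v\,(-\partial_t\varphi+\Lambda\varphi)\,dx'dt\Big|\leq C\iint\varphi\,dx'dt+C\eps^{1/2}\iint|-\partial_t\varphi+\Lambda\varphi|\,dx'dt.$$
\end{lemma}

\begin{proof}
Consider the infimal convolution
$$v_\eps(x',t):=\min\Big\{v(y',t')+\frac{|x'-y'|^2+(t-t')^2}{\eps^2}:\ |y'|\leq\tfrac18,\ -\tfrac12\leq t'\leq0\Big\}$$
for $(x',t)\in B'_{3/32}\times(-\frac7{16},-2\eps)$. Any minimum point $(y',t')$ is within distance $\sqrt2\,\eps$ of $(x',t)$, so it is interior. If also $x'+z\in B'_{3/32}$, we may use $(y'+z,t')$ as a competitor for $(x'+z,t)$, and we get
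\begin{equation}\label{transl}
v_\eps(x'+z,t)-v_\eps(x',t)\leq v(y'+z,t')-v(y',t').
\end{equation}
From \eqref{modv}, \eqref{transl} and the concavity of $v_\eps-|x'|^2/\eps^2$ in $x'$,
\begin{equation}\label{propsInf}
0\leq v-v_\eps\leq C\eps^{1/2},\qquad|\nabla v_\eps|\leq C,\qquad|\partial_tv_\eps|\leq\frac C\eps,\qquad\delta^2v_\eps\geq-\frac{2|z|^2}{\eps^2}.
\end{equation}

\vspace{4pt}
\noindent STEP 1: \emph{A pointwise inequality.} Let $(x',t)$, with $|x'|<\frac5{64}$, be a point of differentiability of $v_\eps$, and let $(y',t')$ be a corresponding minimum point. The paraboloid
$$\psi(\xi',\tau):=\eps v_\eps(x',t)-\frac{|x'-\xi'|^2+(t-\tau)^2}\eps$$
touches $w$ from below at $(y',t')$. Its first derivatives there are those of $\eps v_\eps$ at $(x',t)$. By \eqref{transl} and the monotonicity of $\G$ we have $N[w](y',t')\leq N[\eps v_\eps](x',t)$. Thus Lemma \ref{lemGraph} gives, at $(x',t)$,
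\begin{equation}\label{nonlin}
\frac{\partial_tv_\eps}{a(\eps\nabla v_\eps)}+\frac1\eps N[\eps v_\eps]\geq-C.
\end{equation}
By \eqref{propsInf}, the first term differs from $\partial_tv_\eps$ by at most $C\eps$. In the second we use \eqref{mu}, where now $1-C\eps^2\leq\mu\leq1$. We have no control on the positive part of $\delta^2v_\eps$, but there $\mu\,\delta^2v_\eps\leq\delta^2v_\eps$. The negative part is controlled by semiconcavity. In both cases
$$\mu\,\delta^2v_\eps\leq\delta^2v_\eps+C\eps^2\,\frac{2|z|^2}{\eps^2}.$$
The function $|z|^{2-n-s}\vartheta(z)$ is integrable in $\R^{n-1}$. Hence $\Lambda v_\eps$ is well defined in $(-\infty,+\infty]$, and \eqref{nonlin} becomes
$$\partial_tv_\eps+\Lambda v_\eps\geq-C\quad\mbox{ a.e. in }B'_{5/64}\times(-\tfrac7{16},-2\eps).$$

\vspace{4pt}
\noindent STEP 2: \emph{Integration.} For every fixed $z$ we have $\int v_\eps\,\delta^2\varphi\,dx'=\int\varphi\,\delta^2v_\eps\,dx'$. By \eqref{propsInf}, the function $\varphi\,\delta^2v_\eps\,\vartheta|z|^{-n-s}$ is bounded from below by an integrable function of $(x',t,z)$. Tonelli's theorem therefore gives $\iint v_\eps\Lambda\varphi=\iint\varphi\,\Lambda v_\eps$. Since $v_\eps$ is Lipschitz in $t$, STEP 1 yields
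$$\iint v_\eps(-\partial_t\varphi+\Lambda\varphi)\geq-C\iint\varphi.$$
Replacing $v_\eps$ by $v$ with \eqref{propsInf} proves one half of the lemma. The other half follows by reflecting $x_n$ and exchanging $F^+$ and $F^-$, which turns $v$ into $-v$.
\end{proof}

\begin{prop}\label{propImpr}
There are $r_1\in(0,\frac1{64})$ and $\eps_1>0$, depending only on $n$ and $s$, such that the following holds. If $\eps\leq\eps_1$ and $(0,0)$ belongs to the closure of $\Gamma\cap Q_1$, then the solution is $r_1^{s/2}\eps$-flat in $Q_{r_1}$ in a direction $\nu$ with $|\nu-e_n|\leq C\eps$.
\end{prop}

\begin{proof}
Let $\bar v$ be the convolution of $v$ with a standard mollifier in $(x',t)$ of radius $\ell:=\eps^{1/4}$. We use the translates of the mollifier as test functions in Lemma \ref{lemInf}. For them $\|-\partial_t\varphi+\Lambda\varphi\|_{L^1}\leq C\ell^{-2}=C\eps^{-1/2}$, so that
$$|\partial_t\bar v+\Lambda\bar v|\leq C\quad\mbox{ in }B'_{1/16}\times(-\tfrac38,-2\ell].$$
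By \eqref{modv}, $|\bar v|+|\nabla\bar v|\leq C$ and $|v-\bar v|\leq C\eps^{1/8}$. We apply Lemma \ref{lemHeat} with $\beta=\frac34s$ and $T=-2\ell$. Using $v(0,0)=0$, and \eqref{modv} for $t>T$, we find $p$ with $|p|\leq C$ such that
\begin{equation}\label{approx}
|w(x',t)-\eps p\cdot x'|\leq C\eps\Big(\big(|x'|+|t|^{1/\sigma}\big)^{1+\beta}+\eps^{1/8}\Big)\quad\mbox{ in }B'_{1/32}\times(-\tfrac14,0).
\end{equation}

Let $\Pi':=\{y_n\leq\eps p\cdot y'\}$, let $\nu$ be its outer normal and let $D'(t)$ be the corresponding set of Definition \ref{defFlat}. Take $r<\frac1{64}$ and $t\in(-r^\sigma,0)$. For $r\leq\rho\leq\frac1{32}$, \eqref{approx} shows that $D'(t)\cap B_\rho$ lies within distance $C\eps(\rho^{1+\beta}+\eps^{1/8})$ of $\partial\Pi'$. Outside $B_{1/32}$ we use \eqref{tail} and the inclusion $D'(t)\subset D(t)\cup(\Pi\triangle\Pi')$. Summing over dyadic annuli, and recalling that $\beta<s$, we get
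$$r^s\int_{D'(t)\setminus B_r}K\leq C\eps\big(r^\beta+\eps^{1/8}r^{-1}+r^s\big).$$
So the solution is $C\eps(r^\beta+\eps^{1/8}r^{-1})$-flat in $Q_r$ in the direction $\nu$. It remains to choose $r_1$ with $Cr_1^\beta\leq\frac12r_1^{s/2}$, and then $\eps_1$ with $C\eps_1^{1/8}r_1^{-1}\leq\frac12r_1^{s/2}$.
\end{proof}

\subsection{Higher regularity}
Once the gradient is H\"older continuous, \eqref{mu} allows us to read the equation as a linear one with H\"older coefficients.

\begin{lemma}\label{lemBoot}
In the situation of Lemma \ref{lemGraph}, let $I=(t_*,0)$ with $t_*\geq-1$. Assume that $w$ and $\nabla w$ are uniformly continuous, that $|\nabla w|\leq c_2$ for a small constant $c_2(n,s)$, and that $\sup_t\|w(\cdot,t)\|_{C^{1+\gamma}(B'_b)}\leq M$, where $\gamma>0$ and $\gamma,\sigma+\gamma\notin\mathbb N$. Then, for every small $\varrho>0$, in $B'_{b-5\varrho}\times(t_*+2\varrho,0)$ we have
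$$\sup_t\|w(\cdot,t)\|_{C^{\sigma+\gamma}}+\|\partial_tw\|_{L^\infty}\leq C(\gamma,M,\varrho),\qquad\partial_tw=-a(\nabla w)H_{F^+(t)}\ \mbox{ a.e.}$$
\end{lemma}

\begin{proof}
STEP 1: \emph{Localization.} Let $k_0:=a(\nabla w)\mu_w$ and $f^\pm:=-a(\nabla w)\Phi^\pm(x',w,t)$. We have $p_\pm=\mp\int_0^1\nabla w(x'\pm\tau z,t)\cdot\frac z{|z|}\,d\tau$. Hence $k_0$ is bounded in $C^\gamma$ with respect to $x'$ and uniformly continuous in $(x',t)$, in both cases uniformly in $|z|<\varrho$. Also $\frac12\leq k_0\leq2$ if $c_2$ is small. By Lemma \ref{lemGraph}, $f^\pm$ are bounded in $C^\gamma$ with respect to $x'$, $f^+$ is upper and $f^-$ is lower semicontinuous, and $f^+=f^-$ for a.e. $t$.

Choose a smooth cut-off $\zeta(x',t)\geq0$ which equals $1$ in $B'_{b-5\varrho}\times(t_*+2\varrho,0)$ and vanishes for $|x'|\geq b-4\varrho$ and for $t\leq t_*+\varrho$. Choose also $\eta\in C_c^\infty(B'_{b-2\varrho})$ with $0\leq\eta\leq1$ and $\eta=1$ in $B'_{b-3\varrho}$. Set
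$$U:=\zeta w,\qquad k:=\eta\vartheta k_0+1-\eta\vartheta.$$
Then $k$ satisfies the assumptions of Lemma \ref{lemSchauder}, and $L_kU+w\,\partial_t\zeta=\zeta\,a(\nabla w)N[w]+J$, where
$$J:=w\,\partial_t\zeta+\int\big(\delta^2U-\zeta\,\delta^2w\big)\frac{\vartheta k_0\,dz}{|z|^{n+s}}+\int\delta^2U\,\frac{(1-\eta\vartheta)\,dz}{|z|^{n+s}}.$$
By \eqref{comm}, the $C^\gamma$ norm in $x'$ of $\delta^2U-\zeta\,\delta^2w$ is at most $C|z|^2$. The last integrand vanishes for $|z|<\varrho/2$. So $J$ is uniformly continuous, and bounded in $C^\gamma$ with respect to $x'$.

Put $g^\pm:=\zeta f^\pm+J$. We claim that if $\psi$ is smooth and $U-\psi$ has a maximum at $(x',t)$, global in space and local in time, then
\begin{equation}\label{linvisc}
\partial_t\psi+L_k\psi\leq\partial_t\psi+L_kU\leq g^+\quad\mbox{ at }(x',t).
\end{equation}
We may assume that the maximum is zero. If $\zeta(x',t)>0$, then $\psi/\zeta$ touches $w$ from above, and \eqref{linvisc} is Lemma \ref{lemGraph}(i). If $\zeta(x',t)=0$, then $\zeta$ vanishes to second order at this point, so $\partial_t\psi=\partial_t\zeta=0$ and $L_kU=J$. At minimum points the reverse inequalities hold with $g^-$.

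\vspace{4pt}
\noindent STEP 2: \emph{Comparison with the Schauder solution.} Let $U^*$ be given by Lemma \ref{lemSchauder} with right hand side $g^+$. It is Lipschitz in $t$, and it is enough to prove that $U=U^*$.

Fix $T\in(t_*,0)$ and extend $U^*$ and $g^+$ by zero for $t<t_*$. Let $U_j^*$ and $g_j$ be their convolutions with a standard mollifier in $(x',t)$ of radius $1/j$. The function $\int|\delta^2U^*||z|^{-n-s}dz$ is bounded and $k$ is uniformly continuous in $(x',t)$. Hence $U_j^*\to U^*$ and
$$\partial_tU_j^*+L_kU_j^*-g_j\to0\quad\mbox{ uniformly in }\R^{n-1}\times[t_*,T].$$
Let $m_j(t):=\sup_{x'}\big(\zeta f^+-(\zeta f^+)_j\big)_+$, where $(\zeta f^+)_j$ is the mollification of $\zeta f^+$. These functions are upper semicontinuous and uniformly bounded. They tend to zero for a.e. $t$, by Lebesgue's differentiation theorem and the equicontinuity of $\zeta f^+$ in $x'$. By \eqref{major} there are smooth functions $B_j\geq0$ with $B_j'\geq m_j$ and $B_j\to0$ uniformly. For small $\kappa>0$ consider
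$$\psi:=U_j^*+B_j+\frac\kappa{T-t}+\kappa^2\sqrt{1+|x'|^2}.$$
Since $\sigma>1$, the function $L_k\sqrt{1+|x'|^2}$ is bounded. For $j$ large we thus have $\psi>U$ at $t=t_*$ and
$$\partial_t\psi+L_k\psi\geq g^++\kappa-C\kappa^2-o(1)>g^+.$$
By \eqref{linvisc}, $U-\psi$ cannot have a positive maximum in $\R^{n-1}\times[t_*,T)$. Letting $j\to\infty$ and then $\kappa\to0$ we get $U\leq U^*$. Since $g^+=g^-$ for a.e. $t$, the symmetric argument gives $U\geq U^*$.
\end{proof}

\subsection{Proof of Theorem \ref{Flat}}
Let $|x_0'|\leq\frac12$, $|x_{0,n}|\leq\delta_0$, $t_0\in(-\frac12,0]$ and $r_0<\frac14$. By hypothesis, the solution is $\eps$-flat in $Q_{r_0}(x_0,t_0)$ in the direction $e_n$, with
$$\eps=C\big(\delta_0r_0^{-1}+r_0^s\big).$$
The term $r_0^s$ accounts for the part of the tail outside $B_1$. We choose $r_0$ and then $\delta_0<r_0/2$, depending only on $n$ and $s$, so that $\eps\leq\eps_1$ and the products $C\eps$ below are smaller than $c_2$. Proposition \ref{propLip}, applied in these cylinders, shows that in $B'_{1/2}\times(-\frac12,\frac12)$ and for $t\in(-\frac12,0)$ the solution is described by a continuous function $w$ with $|w|\leq\delta_0$ and $|\nabla w|\leq C\eps$.

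Now let $t_0<0$ and $x_0=(x_0',w(x_0',t_0))$. By the continuity of $w$, the point $(x_0,t_0)$ is a limit of points of $\Gamma$ at earlier times. We can therefore iterate Proposition \ref{propImpr}, rotating and rescaling at each step. We obtain directions $\nu_j$, with $\nu_0=e_n$ and $|\nu_{j+1}-\nu_j|\leq C\eps r_1^{js/2}$, in which the solution is $\eps r_1^{js/2}$-flat in $Q_{r_0r_1^j}(x_0,t_0)$. These directions converge to a vector close to $e_n$. Hence there is $p=p(x_0',t_0)$ such that
$$|w(x',t)-w(x_0',t_0)-p\cdot(x'-x_0')|\leq C\big(|x'-x_0'|+|t-t_0|^{1/\sigma}\big)^{1+\frac s2},\qquad t\leq t_0.$$
Thus $p=\nabla w(x_0',t_0)$. Comparing the expansions at two points on the earlier of their time slices, we get
$$|\nabla w(x',t)-\nabla w(y',t')|\leq C\big(|x'-y'|+|t-t'|^{1/\sigma}\big)^{s/2}.$$

We can now apply Lemma \ref{lemBoot}, starting from $\gamma=s/2$. Each application raises the spatial regularity by $s$; we decrease the exponent slightly when needed to avoid integers. The loss in the size of the cylinder is as small as we wish. After finitely many steps we reach any given order of differentiability in $B'_{1/4}\times(-\frac14,0)$. The same lemma gives the bound on $\partial_tw$ and the equation. \qed

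\section{Level sets are smooth almost everywhere}
\subsection{Proof of Theorem \ref{Generic}}
We first check that $u$ is Lipschitz. Comparison with its translates gives $|u(x,t)-u(y,t)|\leq\|\nabla g\|_\infty|x-y|$. At a point where $\nabla g(x)\neq0$, the set $\{g\geq g(x)\}$ has interior and exterior tangent balls of radius $|\nabla g(x)|/\|D^2g\|_\infty$. Therefore
$$|\nabla g(x)|\,|H_{\{g\geq g(x)\}}(x)|\leq C\|D^2g\|_\infty^s\|\nabla g\|_\infty^{1-s}=:M.$$
So $g+Mt$ is a supersolution and $g-Mt$ is a subsolution of \eqref{level}. By comparison $|u(\cdot,\tau)-g|\leq M\tau$, and then $|u(\cdot,t+\tau)-u(\cdot,t)|\leq M\tau$ for all $t,\tau\geq0$.

Let $\mathcal N$ be the set of points $(x,t)$, $t>0$, at which either $u$ is not differentiable or its spatial gradient vanishes. Let $\lambda$ be a non-fattening level, and let $(x_0,t_0)\notin\mathcal N$ satisfy $u(x_0,t_0)=\lambda$. In the cylinder
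$$B_r(x_0)\times\big(t_0-\tfrac78r^\sigma,\,t_0+\tfrac18r^\sigma\big)$$
we have $u(x,t)-\lambda=\nabla u(x_0,t_0)\cdot(x-x_0)+o(r)$ as $r\to0$, because $\sigma>1$. For small $r$, after rotating and rescaling, the pair $(\{u\geq\lambda\},\{u\leq\lambda\})$ satisfies the hypothesis of Theorem \ref{Flat}. The point $(x_0,t_0)$ is sent to $(0,-\frac18)$, so it is regular. We have shown that
$$\Sigma_\lambda\subset\mathcal N\cap\{u=\lambda\}$$
for all but countably many $\lambda$.

Finally we apply the coarea formula to the Lipschitz map $(x,t)\mapsto(u(x,t),t)$, whose Jacobian is $|\nabla u|$. By Rademacher's theorem,
$$\int_\R\int_0^\infty\HH^{n-1}\big(\mathcal N(t)\cap\{u(\cdot,t)=\lambda\}\big)\,dt\,d\lambda=\iint_{\mathcal N}|\nabla u|\,dx\,dt=0,$$
and the theorem follows. \qed

\subsection{Proof of Theorem \ref{MeanConvex}}
We begin by showing that the flow is described by a Lipschitz arrival time. This is a known consequence of the comparison principle (see \cite{CNR}), and we include the short argument. Write $F^+:=\{u\geq1\}$, and let $d$ be the signed distance to $\partial E_0$, positive in $E_0$. There are $c_0,\rho_0>0$ such that, for $|\rho|\leq\rho_0$, the set $\{d\geq\rho\}$ is smooth and has curvature larger than $c_0$. By the continuity of $u$, there is $t_1\in(0,\rho_0/c_0)$ such that $F^+(t)\subset\{d>-\rho_0\}$ for $t\leq t_1$.

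Suppose that, for some $\kappa>0$, the function $c_0t-d(x)-\kappa/(t_1-t)$ has a non-negative maximum on $F^+\cap\{t<t_1\}$, at a point $(x,t)$. Then $t>0$, $|d(x)|\leq\rho_0$ and $F^+(t)\subset\{d\geq d(x)\}$, so that $H_{F^+(t)}(x)>c_0$. But Definition \ref{defVisc} gives $H_{F^+(t)}(x)\leq c_0$. This contradiction shows that $F^+(\tau)\subset\{d\geq c_0\tau\}$ for $\tau<t_1$.

Let $0<\tau<t_1$ and $|h|<c_0\tau$. Then $F^+(\tau)+h\subset\{g>1\}$. By compactness there is $\kappa>0$ such that $g(x+h)\geq1+\kappa$ whenever $u(x,\tau)\geq1-\kappa$. Take a continuous non-decreasing function $\Theta$ which equals $0$ on $(-\infty,1-\kappa]$ and $1+\kappa$ on $[1,\infty)$. Then $\Theta(u(x,\tau))\leq g(x+h)$, and by comparison $\Theta(u(x,t+\tau))\leq u(x+h,t)$. Hence
\begin{equation}\label{nested}
F^+(t+\tau)+h\subset\{u(\cdot,t)>1\}\quad\mbox{ for all }t\geq0.
\end{equation}

Define $T(x):=\sup\{t:u(x,t)\geq1\}$ for $x\in E_0$, and $T(x):=0$ otherwise. Iterating \eqref{nested} and using that $E_0$ is bounded, we see that $T$ is finite. The case $h=0$ shows that, for $t>0$,
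$$\{u\geq1\}=\{t\leq T(x)\},\qquad\{u\leq1\}=\{t\geq T(x)\}.$$
The general case gives $T(x+h)\geq T(x)-\tau$, so $T$ is Lipschitz. In particular $\Gamma$ is contained in the graph of $T$, and the solution is non-fattening.

Let $x_0$ be a point where $T(x_0)>0$ and $T$ is differentiable with $\nabla T(x_0)\neq0$. As in the previous proof, applied now to the function $T(x)-t$, Theorem \ref{Flat} shows that $(x_0,T(x_0))$ is regular. Thus $\Sigma(t)\subset\mathcal N\cap\{T=t\}$, where $\mathcal N$ is the set of points at which $T$ is not differentiable or $\nabla T=0$. By the coarea formula,
$$\int_0^\infty\HH^{n-1}\big(\mathcal N\cap\{T=t\}\big)\,dt\leq\int_{\mathcal N}|\nabla T|\,dx=0,$$
which completes the proof. \qed

\begin{thebibliography}{99}

\bibitem{ASS} S. Armstrong, L. Silvestre, C. Smart, \textit{Partial regularity of solutions of fully nonlinear, uniformly elliptic equations}, Comm. Pure Appl. Math. 65 (2012), 1169--1184.

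\bibitem{BM} B. Barrios, M. Medina, \textit{Equivalence of weak and viscosity solutions in fractional non-homogeneous problems}, Math. Ann. 381 (2021), 1979--2012.

\bibitem{B} K. Brakke, \textit{The motion of a surface by its mean curvature}, Mathematical Notes 20, Princeton University Press, 1978.

\bibitem{CRS} L. Caffarelli, J.-M. Roquejoffre, O. Savin, \textit{Nonlocal minimal surfaces}, Comm. Pure Appl. Math. 63 (2010), 1111--1144.

\bibitem{CS} L. Caffarelli, P. Souganidis, \textit{Convergence of nonlocal threshold dynamics approximations to front propagation}, Arch. Ration. Mech. Anal. 195 (2010), 1--23.

\bibitem{C} S. Cameron, \textit{Eventual regularization of fractional mean curvature flow}, preprint, 2019.

\bibitem{CDNV} A. Cesaroni, S. Dipierro, M. Novaga, E. Valdinoci, \textit{Fattening and nonfattening phenomena for planar nonlocal curvature flows}, Math. Ann. 375 (2019), 687--736.

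\bibitem{CN} A. Cesaroni, M. Novaga, \textit{Fractional mean curvature flow of Lipschitz graphs}, Manuscripta Math. 170 (2023), 427--451.

\bibitem{CMP} A. Chambolle, M. Morini, M. Ponsiglione, \textit{Nonlocal curvature flows}, Arch. Ration. Mech. Anal. 218 (2015), 1263--1329.

\bibitem{CNR} A. Chambolle, M. Novaga, B. Ruffini, \textit{Some results on anisotropic fractional mean curvature flows}, Interfaces Free Bound. 19 (2017), 393--415.

\bibitem{CSV} E. Cinti, C. Sinestrari, E. Valdinoci, \textit{Neckpinch singularities in fractional mean curvature flows}, Proc. Amer. Math. Soc. 146 (2018), 2637--2646.

\bibitem{CL} M. Cozzi, L. Lombardini, \textit{On nonlocal minimal graphs}, Calc. Var. Partial Differential Equations 60 (2021), Paper No. 136.

\bibitem{DSVV} S. Dipierro, O. Savin, E. Valdinoci, R. Villa, \textit{Regularity theory for non-local almost minimal surfaces via Euler-Lagrange inequalities at small scales}, arXiv:2610.38940.

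\bibitem{ES} L. C. Evans, J. Spruck, \textit{Motion of level sets by mean curvature IV}, J. Geom. Anal. 5 (1995), 77--114.

\bibitem{I} C. Imbert, \textit{Level set approach for fractional mean curvature flows}, Interfaces Free Bound. 11 (2009), 153--176.

\bibitem{Stat} \textit{Improvement of flatness for stationary nonlocal minimal surfaces}, arXiv:2612.16649.

\bibitem{IL} H. Ishii, P.-L. Lions, \textit{Viscosity solutions of fully nonlinear second-order elliptic partial differential equations}, J. Differential Equations 83 (1990), 26--78.

\bibitem{JJ} V. Julin, P. Juutinen, \textit{A new proof for the equivalence of weak and viscosity solutions for the $p$-Laplace equation}, Comm. Partial Differential Equations 37 (2012), 934--946.

\bibitem{JL} V. Julin, D. A. La Manna, \textit{Short time existence of the classical solution to the fractional mean curvature flow}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 37 (2020), 983--1016.

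\bibitem{KT} K. Kasai, Y. Tonegawa, \textit{A general regularity theory for weak mean curvature flow}, Calc. Var. Partial Differential Equations 50 (2014), 1--68.

\bibitem{MP} R. Mikulevi\v cius, H. Pragarauskas, \textit{On the Cauchy problem for integro-differential operators in H\"older classes and the uniqueness of the martingale problem}, Potential Anal. 40 (2014), 539--563.

\bibitem{M} J. Moy, \textit{$C^{1,\alpha}$ regularity of hypersurfaces of bounded nonlocal mean curvature in Riemannian manifolds}, arXiv:2303.02496.

\bibitem{SV} M. S\'aez, E. Valdinoci, \textit{On the evolution by fractional mean curvature}, Comm. Anal. Geom. 27 (2019), 211--249.

\bibitem{S} O. Savin, \textit{Small perturbation solutions for elliptic equations}, Comm. Partial Differential Equations 32 (2007), 557--578.

\bibitem{Wa} Y. Wang, \textit{Small perturbation solutions for parabolic equations}, Indiana Univ. Math. J. 62 (2013), 671--697.

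\bibitem{W} B. White, \textit{The size of the singular set in mean curvature flow of mean-convex sets}, J. Amer. Math. Soc. 13 (2000), 665--695.

\end{thebibliography}
\end{document}
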